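\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\zz}{\mathbf Z}
\newcommand{\ff}{\mathbf F}
\newcommand{\GG}{\mathbf G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\calv}{\mathcal V}
\newcommand{\cale}{\mathcal E}
\newcommand{\caln}{\mathcal N}
\newcommand{\calg}{\mathcal G}
\newcommand{\KK}{\mathsf K}
\newcommand{\LL}{\mathsf L}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}

\title{Higher-order Seifert forms do not detect\\ homotopy ribbon knots}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a knot $K$ that shares a Seifert matrix, and all solvable quotients of its group, with a torus knot $T$. The knot $K\#-T$ is $(n)$--solvable for every $n$ and satisfies the homological criterion of Friedl and Teichner, but it is neither homotopy ribbon nor doubly slice in the topological category.
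\end{abstract}

\noindent\textbf{AMS Classification}\quad 57K10; 57N70, 57K40

\noindent\textbf{Keywords}\quad Concordance, Seifert matrix, solvable filtration, homotopy ribbon

\section{Introduction}

A Seifert matrix determines the image of a knot in Levine's algebraic concordance group \cite{le}. If the Alexander polynomial is trivial it determines the topological concordance class as well, by Freedman's theorem \cite{fq}. Livingston \cite{li} proved that a Seifert matrix belongs to infinitely many concordance classes as soon as some prime power branched cover has nontrivial first homology, and Kim \cite{ki} extended this to every nontrivial Alexander polynomial. Cochran and Kim \cite{ck} constructed non--concordant knots whose higher-order Alexander invariants agree to any given finite order. In each of these results the knots are told apart further down the derived series of the knot group. This leaves the question of whether the whole derived series is enough.

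The question has two standard forms. One asks whether a knot that is $(n)$--solvable for every $n$, in the sense of Cochran, Orr and Teichner \cite{cot}, must be slice. For the other, let $M$ be the zero surgery on a knot. The knot is \emph{homotopy ribbon} if it bounds a locally flat disk whose exterior $W$ has $\pi_1M\to\pi_1W$ onto. Friedl and Teichner \cite{ft} considered epimorphisms from $\pi_1M$ to the group $G$ of a ribbon disk that satisfy
\[
\operatorname{Ext}^1_{\zz G}\bigl(H_1(M;\zz G),\zz G\bigr)=0. \tag{Ext}
\]
For $G=\zz$ this is Freedman's hypothesis. They proved that it also produces a homotopy ribbon disk for $G=\zz[1/2]\rtimes\zz$, and proposed it as a criterion for ribbon groups in general. We prove the following, in which $E_K$ denotes the exterior of $K$.

\begin{theorem}\label{main}
There are a torus knot $T$, with group $G$, and a knot $K\subset S^3$ with these properties.
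\begin{enumerate}
\item $K$ and $T$ have a common Seifert matrix. There is a map $E_K\to E_T$, a homeomorphism on the boundary, inducing an epimorphism of groups with perfect kernel.
\item $K\#-T$ is $(n)$--solvable for every $n$, and satisfies \textup{(Ext)} for an epimorphism onto the ribbon group $G$.
\item $K\#-T$ bounds no locally flat disk in $B^4$ whose exterior $W$ has
$H_1(\partial W;\zz[t^{\pm1}])\to H_1(W;\zz[t^{\pm1}])$ onto. In particular it is not homotopy ribbon and not doubly slice.
\end{enumerate}
\end{theorem}

Thus the Friedl--Teichner criterion fails, and no condition that follows from $(n)$--solvability for all $n$ can characterize homotopy ribbon knots. With the unknot in place of $T$, property (1) would say that $\Delta_K(t)=1$, and $K$ would be both homotopy ribbon and doubly slice.

The theorem stops short of showing that $K\#-T$ is not slice, and we do not know whether it is. Either answer is significant: \emph{either some slice knot is not homotopy ribbon, or some knot that is $(n)$--solvable for all $n$ is not slice.}

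Our obstruction says that a certain $2$--complex does not embed in a $4$--manifold without second homology. Put $r=530$ and $[x,y]=xyx^{-1}y^{-1}$. Take six letters $\alpha_i$, $i\in\{\pm1,\pm2,\pm3\}$. For each of the twenty triples $\ell$ of these indices and each $i\in\ell$, take $r$ new letters $m_1,\dots,m_r$, depending on $(\ell,i)$, and put
\[
c_{\ell,i}=[m_r,[\,\cdots,[m_2,[m_1,\alpha_i]]\cdots]].
\]
A \emph{test word} is a word in the sixty symbols $c_{\ell,i}$ with this property: for each $\ell=\{i<j<k\}$, deleting the symbols of the other triples leaves $[[c_{\ell,i},c_{\ell,j}],c_{\ell,k}]^{\pm1}$, modulo commutators of weight four in these three symbols.

A \emph{clasp configuration} in a $4$--manifold $X$ is a polyhedron $Q=Q_0\cup\bigcup_iD_i$, in a smooth open subset of the interior, such that:
\begin{itemize}
\item $Q_0$ is compact and connected. Its group is generated by elements $\alpha_i$, the $60r$ elements $m$, and possibly finitely many others, and some test word vanishes in it. The generators other than the $\alpha_i$ are called \emph{marks}.
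\item $D_i$ is a smoothly embedded disk meeting $Q_0$ exactly in its boundary, which represents the conjugacy class of $\alpha_i$. The six disks are disjoint, except that $D_i$ and $D_{-i}$ meet transversely in one interior point.
\item The marks, together with loops $s_1,s_2,s_3$ in $Q$ that change disks once at the respective double points, are linearly independent in $H_1(X;\ff_5)$.
\end{itemize}

\begin{theorem}\label{config}
If a compact connected oriented topological $4$--manifold $X$ contains a clasp configuration, then $H_2(X;\ff_5)\ne0$.
\end{theorem}

For topological $4$--manifolds we refer to \cite{fq}, for solvability to \cite{cot}, and for Borromean surgery on Y--graphs to \cite{ggp,ha,ct}.

\medskip
\noindent\textbf{Remark}\quad
These results conflict with the conjecture that four-dimensional surgery works for all fundamental groups. We recall, but have not been able to consult or confirm, announcements by OpenAI in 2026 of counterexamples to disk embedding by a ``marked tensor obstruction''. That recollection prompted our use of marked formal flat connections in positive characteristic. We claim no priority for that idea or for the failure of surgery, and no such result is assumed here. Cutting along disjoint hypersurfaces and choosing a side of each cut goes back to the A--B slice problem and its arbiters \cite{fl,fk}. Lemma \ref{cob} is an elementary analogue of the Lagrangian neighborhood theorem of \cite{js}, and the rings in Lemma \ref{tree} come from the work of Eizenbud and Lichtman \cite{el}; compare \cite{kie}.

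\section{Proof of Theorem \ref{main}}

From now on $\ff=\ff_5$, and homology and Betti numbers have coefficients in $\ff$ unless others are shown. Theorem \ref{config} is proved in the next section.

\medskip
\noindent\textbf{A handlebody in $E_T$.}\quad
Let $g=60r+4$. Choose $k\equiv1\pmod 6$ so large that $a=(5^k+1)/3$ exceeds $2^{2g+1}$. Then $a$ is prime to $3$. Let $T$ be the $(3,a)$ torus knot and let $q=3a$. A superscript $q$ denotes the $q$--fold cyclic cover.

The exterior $E_T$ is a union of solid tori $V$ and $V'$ along an annulus $A$ made of regular Seifert fibers, where the core of $V$ links $T$ three times. We have $E_T^q=F\times S^1$, with $F$ a thickening of the complete bipartite graph on $3+a$ vertices. The lifts of $A$ correspond to the edges of this graph. Label them equivariantly by the deck group $\zz/3\times\zz/a$, so that $A_{(i,j)}$ lies between the $i$th lift of $V$ and the $j$th lift of $V'$. A lift of a meridian of $T$ starting in the $0$th lift of $V$ crosses $A_{(0,j)}$ and then $A_{(1,j)}$, for some $j$.

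Choose $g$ loops in $E_T$, each a band sum of two oppositely oriented meridians along a band in $V$, and join them to a base point by arcs in $V$. Each loop bounds a disk in $S^3$ made of two meridian disks and the band. We take these disks to be disjoint from each other and from the interiors of the arcs. A regular neighborhood $H$ of the resulting graph lifts homeomorphically to $E_T^q$. By winding the bands and arcs around $V$, we arrange that in one lift, the \emph{main} lift, the $l$th loop crosses exactly the four annuli labelled by
\[
\{0,1\}\times\{2^{2l-1},2^{2l}\}.
\]
This choice has the following consequence.
\begin{itemize}
\item[$(*)$] A given lift of $A$ meets exactly $4g$ lifts of $H$, each in one meridian disk. All the loops of these $4g$ lifts are linearly independent in $H_1(F)$.
\end{itemize}
Indeed, the lifts meeting $A_{e_0}$ are the translates of the main lift by $e_0-e$, where $e$ is one of the $4g$ labels above. Given $e$ and $l$, pick a label $e'$ of the $l$th loop differing from $e$ in both coordinates. The difference $e'-e$ determines both $e$ and $e'$. So among all the loops in question, only the $l$th loop of this translate crosses $A_{e_0-e+e'}$.

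\medskip
\noindent\textbf{The knot.}\quad
Name the loops $z$, $s_1,s_2,s_3$, and by the $60r$ letters $m$. We define handlebodies $H_2\subset H_1\subset H_0\subset H$. Let $H_0$ be a thinner neighborhood of the graph with $z$ and its arc omitted. In the middle of the $1$--handle $s_i$ place a small Hopf link $\alpha_i\cup\alpha_{-i}$, and join its two components to the base point along the two halves of the handle. Let $H_1$ be a thin neighborhood of these six based circles and the based loops $m$. Its group is free on the letters $\alpha_i$ and $m$. Let $H_2\subset H_1$ be a neighborhood of a wedge of sixty circles representing the $c_{\ell,i}$. The inclusion $H_2\subset H_0$ is null-homotopic, because the $\alpha_i$ are null-homotopic in $H_0$.

In $H_2$ take a genus twenty surface, a disk with one dual pair of bands for each triple $\ell=\{i<j<k\}$. The first band of the pair is small, untwisted and unknotted, and the second follows $c_{\ell,k}$. Compressing along the small bands gives a disk $\Delta_0\subset H_2$ with the same boundary $\gamma_0$. Let $Y_\ell\subset H_2$ be a Y--graph disjoint from the surface, whose $0$--framed leaves are $c_{\ell,i}$, $c_{\ell,j}$, and a meridian of the small band of $\ell$. Since the last leaf bounds a disk, Borromean surgery on $Y_\ell$ does not change $H_2$. Its effect is to carry the small band along a commutator of the other two leaves \cite{ha,ct}. After all twenty surgeries $\gamma_0$ becomes a framed knot $\gamma\subset H_2$, with the surface framing, that represents a test word.

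Let $\gamma'$ be a band sum of $\gamma$ with a $0$--framed meridian of $z$. The band lies in $H\cap V$, follows the arc of $z$, and leaves each of $H_2,H_1,H_0$ once. We choose it before the Borromean surgeries, meeting $\Delta_0$ only along its end, so that it also defines a curve $\gamma_0'$. Perform surgery on $z\cup\gamma'$, with framing $0$ on $z$. The disk bounded by $z$ in $S^3$ meets $\gamma'$ once, so the result is $S^3$. Let $K$ be the image of $T$.

\medskip
\noindent\textbf{Properties (1) and (2).}\quad
The curve $\gamma_0'$ is a $0$--framed meridian of $z$. Hence surgery on $z\cup\gamma_0'$ gives back $H$, by a homeomorphism that is the identity away from $z$ and the disk bounded by $\gamma_0'$. So $E_K$ is obtained from $E_T$ by Borromean surgery on the images of the $Y_\ell$. These images are null-homotopic in $E_T$. To see this, note that
\[
\pi_1(H_2-\gamma_0')=\pi_1H_2*\zz,
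\]
that the first factor maps trivially to $G$, and that every leaf has linking number zero with $\gamma_0'$.

Borromean surgery replaces a handlebody by a homology handlebody with the same kernel on the first homology of the boundary. It preserves first homology and linking numbers. Since $T$ has a Seifert surface missing the Y--graphs, $K$ and $T$ have a common Seifert matrix. Since $E_T$ is aspherical and the graphs are null-homotopic, the identity outside their neighborhoods extends to a map $E_K\to E_T$. This map has degree one, so it is onto on $\pi_1$. The corresponding $G$--cover of $E_K$ is obtained from the universal cover of $E_T$ by Borromean surgeries, so its integral first homology vanishes. This proves (1).

The zero surgery on $K\#-T$ is $M=E_K\cup-E_T$. The ribbon knot $T\#-T$ has the disk exterior $E_T\times I$, with group $G$. By the same argument and duality,
\[
H_1(M;\zz G)\cong H_1(\partial(E_T\times I);\zz G)\cong H^2(G;\zz G).
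\]
As $G$ is a two-dimensional duality group, (Ext) holds.

A Borromean surgery is surgery on a six-component link \cite{ggp}: the three leaves, and $0$--framed Borromean rings in a ball, each ring being a meridian of one leaf. Attach $2$--handles to $E_T\times I$ along all these links. The result is a spin manifold with boundary $M$ and group $G$, and each handle gives an immersed sphere. The spheres from the Borromean rings have vanishing intersection and self-intersection numbers over $\zz G$, and those from the leaves are dual to them over $\zz G$. Together they form a basis of the integral second homology. This manifold is therefore an $(n)$--solution for every $n$, which proves (2).

\medskip
\noindent\textbf{Property (3).}\quad
Suppose that $W$ is a disk exterior for which the map on Alexander modules is onto. This holds for a homotopy ribbon disk. By the Mayer--Vietoris sequence it also holds for either half of an unknotted sphere with cross-section $K\#-T$.

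Let tildes denote infinite cyclic covers. The pair $(\widetilde W,\widetilde M)$ has finite-dimensional homology over $\ff$ and satisfies three-dimensional Poincar\'e duality \cite{mi}. Surjectivity thus gives $H_2(\widetilde W)=H_3(\widetilde W)=0$, and the kernel of
\[
H_1(\widetilde E_K)\oplus H_1(\widetilde E_T)\longrightarrow H_1(\widetilde W)
\]
is a $t$--invariant Lagrangian. Now $H_1(\widetilde E_T)=\ff[t]/(\Delta_T)$, and $\Delta_T$ divides $t^q-1$. Since $5^k\equiv-1\pmod q$, the irreducible factors of $t^q-1$ over $\ff$ are distinct and self-reciprocal. So $H_1(\widetilde E_T)$ is an orthogonal sum of non-isomorphic simple modules, and it has no nonzero isotropic submodule. It therefore injects into $H_1(\widetilde W)$, which has the same dimension. Hence $H_*(\widetilde W,\widetilde E_T)=0$. It follows that $H_*(W^q,E_T^q)=0$, and by duality $H_*(W^q,E_K^q)=0$.

Glue $F\times D^2$ to $W^q$ along $E_T^q=F\times S^1$, and call the result $X_0$. Then $H_2(X_0)=0$, and $H_1(X_0)$ is the quotient of $H_1(E_K^q)$ by the class of a fiber in the boundary torus. The Borromean surgeries identify this quotient with $H_1(F)$. So the loops in $(*)$, pushed to the boundaries of the lifts of $H$, are independent in $H_1(X_0)$.

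The boundary of $X_0$ is obtained from
\[
M_0=(F\times S^1)\cup(\partial F\times D^2)
\]
by surgery on all lifts of $z\cup\gamma'$. Choose a lift of $A$ crossed by the main lift of $z$, and cap it with two disks in $\partial F\times D^2$ to form a sphere $\Sigma\subset M_0$. Let $M_1$ be obtained from $M_0$ by the same surgeries, omitting those on $\gamma'$ in the $4g$ lifts of $H$ that meet $\Sigma$. Glue the trace of the omitted surgeries to $X_0$. This gives a manifold $X$ with boundary $M_1$, in which these $4g$ lifts of $\gamma'$ bound disjoint smooth disks. Viewed from $X_0$, the new $2$--handles are attached along the meridians of those lifts, which are homologous up to sign to the corresponding loops $z$. By $(*)$, $H_2(X)=0$, and the loops $s_i$ and $m$ of the $4g$ lifts remain independent in $H_1(X)$.

In $M_1$ the sphere $\Sigma$ has only four punctures. They come from the four lifts of $H$ that cross it along $z$, one of which is the main lift. Let $Q_0$ be the union of the punctured sphere with the following pieces from each of these four lifts:
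\begin{itemize}
\item the handlebody $H_1$ for the main lift, and $H_0$ for the other three;
\item the band and the meridian of $z$ used to form $\gamma'$, and an annulus along $z$ joining that meridian to the puncture;
\item the disk in $X$ bounded by $\gamma'$.
\end{itemize}
By van Kampen's theorem, $\pi_1Q_0$ is the free product of the groups of the four handlebodies, modulo one relation: a product of conjugates of the four curves $\gamma^{\pm1}$ is trivial. Three of these curves are already trivial in their copies of $H_0$. So the test word of the main lift vanishes in $\pi_1Q_0$.

Add an external collar to $X$. In it each Hopf link $\alpha_i\cup\alpha_{-i}$ of the main lift bounds two disks meeting once, with double point loop $s_i$. The marks are the loops $m$ of the main lift and the loops of the other three copies of $H_0$. This is a clasp configuration in a manifold with $H_2=0$, contradicting Theorem \ref{config}. \qed

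\section{Proof of Theorem \ref{config}}

We use an inequality for $4$--manifolds that are cut up according to a graph. Let $Z$ be a closed oriented $4$--manifold, divided by disjoint connected closed hypersurfaces into connected \emph{vertex pieces} $U_v$ and \emph{edge pieces} $C_e$. Each hypersurface has a vertex piece on one side and an edge piece on the other. Each $C_e$ is a cobordism between two of the hypersurfaces, its \emph{ends}, and is either a product or a product with one $2$--handle attached. In the second case each end contains a preferred circle, the attaching circle or the belt circle.

\begin{proposition}\label{ineq}
Let $\calv$ be a set of vertices. Suppose that for each $v\in\calv$ we are given elements $\alpha_i$ and $m$ of $\pi_1U_v$ on which a test word vanishes, and that all the elements $m$, over all $v\in\calv$, are independent in $H_1(Z)$. Let $\cale$ be a set of edges with $2$--handles. Suppose that each of their ends lies in some $U_v$ with $v\in\calv$, and that its preferred circle is freely homotopic in $U_v$ to some $\alpha_i$, different ends in $U_v$ having different indices $i$. Then
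\[
|\cale|-2|\calv|\le1000\,b_2(Z).
\]
\end{proposition}

This is proved in Section 4. The manifold in Theorem \ref{config} need not contain disjoint hypersurfaces dual to the $s_i$. The next lemma supplies such hypersurfaces on large parts of a cover.

\begin{lemma}\label{tree}
Let $Y$ be a finite complex with one vertex, and let $R\subset Y$ be a subcomplex that is a wedge of three circles, with $H_1(Y,R)=H_2(Y,R)=0$. There is a regular cover $(\widetilde Y,\widetilde R)$, with finitely generated torsion-free nilpotent deck group, that has the following property. For a finite set $\calv$ of vertices, let $\calg$ be the graph obtained from $\widetilde R$ by collapsing all other vertices, and all edges between them, to one point. Then the quotient map $\widetilde R\to\calg$ extends over $\widetilde Y$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{config}]
Suppose that $H_2(X)=0$. Doubling preserves the hypotheses, so we may assume that $X$ is closed. Attach $2$--cells to $X$ along the marks, and along further independent loops, until $s_1,s_2,s_3$ form a basis of $H_1$. The resulting space has $H_2=0$. It is homotopy equivalent to a complex $Y$ as in Lemma \ref{tree}, with $R$ formed by the $s_i$.

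Let $\widetilde X$ be the cover of $X$ induced by the lemma. It contains a copy of $Q_0$ for each vertex of $\widetilde R$, and a pair of intersecting disks for each edge. The deck group is amenable. Let $\calv$ run through a F\o lner sequence, and let $\cale$ be the set of edges of $\widetilde R$ with both endpoints in $\calv$. Then $|\cale|=3|\calv|-o(|\calv|)$.

The smooth structure near $Q$ extends over the complement of a point of $X$ \cite[Section 8.2]{fq}. Thus $X$ is the union of a triangulated smooth submanifold and a compact piece lying in a ball. Using lifts of the simplices and of this piece, and taking a regular neighborhood, we obtain a compact submanifold $U\subset\widetilde X$ whose interior contains the copies of $Q_0$ at $\calv$ and their disks, and whose boundary is smooth and is triangulated by $o(|\calv|)$ simplices.

The deck group is residually a finite $5$--group, so $U$ embeds in a regular cover $\widehat X$ of $X$ of $5$--power degree. Vanishing of $H_2$ passes to such covers, since the group ring of a $5$--group over $\ff$ is filtered by trivial modules. Apply this to $X$ with the $2$--cells attached. We find that $H_2(\widehat X)=0$ and that all lifts of the marks are independent in $H_1(\widehat X)$. Therefore $H_2(\partial U)\to H_2(U)$ is onto. The double $Z$ of $U$ has
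\[
b_2(Z)\le2b_2(U)=o(|\calv|),
\]
and the marks at $\calv$ are independent in $H_1(Z)$.

Folding $Z$ onto $U$ and applying Lemma \ref{tree} gives a map $f\colon Z\to\calg$. Since $\calg$ is aspherical, we may homotope $f$ to have the following form. It sends the copy of $Q_0$ at $v\in\calv$ to $v$. It sends each attached disk radially onto the corresponding half-edge, and near each double point it is $|z_1|^2-|z_2|^2$, the two disks being the coordinate planes in $\mathbf C^2$. It sends a neighborhood of each of the finitely many non-smooth points to a vertex. After a perturbation away from the disks, $f$ is smooth near the preimages of the edge midpoints, and its only critical points in these preimages are the double points.

Take as edge pieces the components of the preimages of short intervals about the midpoints. Each is a product or has a single $2$--handle, whose core and cocore lie in the two disks. Different copies of $Q_0$ at $\calv$ lie in different vertex pieces, because $f$ sends them to different vertices. Proposition \ref{ineq} now gives $|\calv|-o(|\calv|)\le o(|\calv|)$, a contradiction.
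\end{proof}

\begin{proof}[Proof of Lemma \ref{tree}]
By Stallings' theorem \cite{st}, the pro--$5$ completion of $\pi_1Y$ is a free pro--$5$ group. Let $\Gamma$ be the image of $\pi_1Y$ in it, and let $\Gamma_n$ be the intersection of $\Gamma$ with the $n$th closed lower central subgroup. Then $\bigcap\Gamma_n=1$, and the factors $\Gamma_n/\Gamma_{n+1}$ are central and torsion-free. Ordering these factors gives compatible bi-invariant orders on the nilpotent groups $\Gamma/\Gamma_n$. The ring $\ff[\Gamma/\Gamma_n]$ is an Ore domain, and its skew field of fractions lies in the Malcev--Neumann skew field of series with well-ordered support \cite{pa}.

Let $\caln_n$ be the ring of series over $\Gamma$, with coefficients in $\ff$, whose support maps finite-to-one onto a well-ordered subset of $\Gamma/\Gamma_n$. Then $\caln_n\subset\caln_{n+1}$, and the union $\caln$ is a skew field. Indeed, for large $n$ the lowest fiber of a given nonzero series is a single term, and the inverse is then a geometric series.

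A square matrix over $\ff\Gamma$ with invertible augmentation is invertible over the group ring of every finite $5$--quotient. So it is injective over each $\ff[\Gamma/\Gamma_j]$, and invertible over both of the associated skew fields. A nonzero vector over $\caln_n$ has nonzero projection to the series over $\Gamma/\Gamma_j$ for large $j$, so the matrix is invertible over $\caln$ as well. Hence the rank of any matrix over any of these skew fields is at least the rank of its augmentation.

Let $(Y_\Gamma,R_\Gamma)$ be the $\Gamma$--cover. Call an $\ff$--valued cochain on it \emph{admissible} if its restriction to each orbit of cells lies in $\caln$. By the rank inequality, the complex of admissible cochains of the pair is exact in degrees $1$ and $2$, and it is zero in degree $0$. So each admissible $1$--cochain on $R_\Gamma$ extends uniquely to an admissible cocycle on $Y_\Gamma$. For an edge $e$ of $R_\Gamma$, let $c_e$ extend its indicator function. The $c_e$ form three $\Gamma$--orbits, so they are all defined over one $\caln_n$. We take $\widetilde Y=Y_\Gamma/\Gamma_n$.

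We claim that $c=c_e$ is a coboundary. Let $\lambda$ be a loop in $Y_\Gamma$. For $j\ge n$, summing over fibers gives a cocycle $c_j$ on $Y_\Gamma/\Gamma_j$, and $c_j(\lambda)=c(\lambda)$ for large $j$. By uniqueness of extensions, $c_j$ is defined over the skew field of fractions, so $\beta c_j$ is finitely supported for some nonzero $\beta\in\ff[\Gamma/\Gamma_j]$. A finitely supported cocycle vanishes on $\lambda$ and its translates: push it forward to a large finite $5$--cover, where $\lambda$ is null-homologous because it is trivial in the pro--$5$ completion. Thus $\beta$ annihilates the series $\sum_gc_j(g\lambda)g$. That series is therefore zero, and the claim follows.

Write $c_e=\delta u_e$, where the function $u_e$ on vertices takes the values $0$ and $1$ at the ends of $e$. Functions with admissible coboundary are closed under sums and products. By uniqueness, such a function is constant if it is constant along every edge of $R_\Gamma$. We use this three times.
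\begin{itemize}
\item The function $u_e^2-u_e$ vanishes. So $u_e$ defines a partition of the vertices into two sets, or \emph{cut}, and $e$ is the only edge of $R_\Gamma$ crossing it.
\item For $e\ne f$, let $x$ be the value of $u_e$ on $f$ and $y$ the value of $u_f$ on $e$. Then $(u_e-x)(u_f-y)$ vanishes. So any two of the cuts are nested.
\item For a vertex $v$, multiply the indicator functions of the sides containing $v$, over the six edges of $R_\Gamma$ at $v$. The product is the indicator function of $v$. So these six cuts separate $v$ from every other vertex.
\end{itemize}

Keep only the cuts of the edges having an endpoint over $\calv$. They form finitely many $\Gamma_n$--orbits. By the definition of $\caln_n$, each edge of $Y_\Gamma$ crosses only finitely many of them. Being nested, they are the edges of a tree $\mathcal T$ on which $\Gamma_n$ acts, with an equivariant map from the vertices of $Y_\Gamma$ to $\mathcal T$ that induces the cuts \cite[Section II.1]{dd}. Extend this map equivariantly over $Y_\Gamma$, sending each retained edge of $R_\Gamma$ to its own edge of $\mathcal T$ and collapsing the other edges of $R_\Gamma$. A vertex over $\calv$ shares its image with no other vertex. Hence $R_\Gamma\to\calg$ factors through $\mathcal T$, and $\widetilde Y\to\mathcal T/\Gamma_n\to\calg$ is the required extension.
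\end{proof}

\section{Proof of Proposition \ref{ineq}}

We attach to the decomposition of $Z$ a power series in a variable $\hbar$. Its order of vanishing is bounded above in terms of $b_2(Z)$, and below in terms of $|\cale|-2|\calv|$.

\medskip
\noindent\textbf{Representations.}\quad
An \emph{algebra} will mean a finite-dimensional commutative local $\ff$--algebra with residue field $\ff$, in which $y^5=0$ for every $y$ in the maximal ideal $\fm$. It is \emph{free} if it has the form $\ff[y_1,\dots,y_n]/(y_1^5,\dots,y_n^5)$. In a free algebra any lift of a basis of $\fm/\fm^2$ is a system of coordinates, partial derivatives are defined, and a homomorphism to another algebra may send the coordinates to arbitrary elements of its maximal ideal.

Give $\ff[x,y]/(x^5,y^5)$ its Poisson bracket. Let $\fg$ be the space of polynomials with no term $x^4y^4$, modulo constants. This is the Hamiltonian algebra $H(2;\underline1)^{(2)}$, an absolutely simple restricted Lie algebra of dimension $23$ \cite[Chapter 4]{sf}. The coefficient of $x^4y^4$ in a product defines a nondegenerate invariant symmetric form on $\fg$. The grading derivation $E$, which multiplies a monomial of degree $j$ by $j-2$, satisfies
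\begin{equation}\label{weight}
\langle E\xi,\eta\rangle+\langle\xi,E\eta\rangle=4\langle\xi,\eta\rangle.
\end{equation}

Let $u(\fg)$ be the restricted enveloping algebra. Its primitive elements are $\fg$, the derivation $E$ extends to it, and its dual $u(\fg)^*$ is a free algebra on $23$ coordinates. For an algebra $P$ let
$\GG(P)=\operatorname{Hom}(u(\fg)^*,P)$, the group of group-like elements of $P\otimes u(\fg)$. It acts on $P\otimes\fg$ by conjugation, preserving the form; we write this action with a dot. The map $\GG(P)\to\GG(P/I)$ is onto, with kernel $I\otimes\fg$ when $I^2=0$.

Let $U$ be a compact connected manifold. The functor $\operatorname{Hom}(\pi_1U,\GG(-))$ is represented by an algebra with tangent space $H^1(U;\fg)$. Write this algebra as $P_U/I_U$, with $P_U$ free and $I_U\subset\fm^2$, and let $\rho$ be the universal representation. There are two natural classes with coefficients twisted by $\rho$. One is the class $\varepsilon\in H^1(U;P_U/I_U\otimes\fg)$ of the cocycle $E(\rho)\rho^{-1}$. The other is the obstruction $o\in H^2(U;I_U/I_U^2\otimes\fg)$ to lifting $\rho$ over $P_U/I_U^2$.

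Let $\bar o$ be the reduction of $o$ modulo $\fm I_U$. Then
\begin{equation}\label{obs}
l(\bar o)\ne0\ \text{ in }H^2(U;\fg)\quad\text{for every nonzero functional $l$ on }I_U/\fm I_U.
\end{equation}
Otherwise, since $H^2(\pi_1U)$ injects into $H^2(U)$, the representation $\rho$ would lift over $P_U/\ker l$. This would give a section $P_U/I_U\to P_U/\ker l$. Such a section is onto on cotangent spaces, hence onto, which is impossible by dimension.

For a closed connected oriented $3$--manifold $N$, choose a \emph{potential} $\Psi_N\in I_N$ representing $\langle\varepsilon\cup o\rangle[N]\in I_N/I_N^2$. It is a formal Chern--Simons function.

\begin{lemma}\label{pot}
We have $\Psi_N\in\fm^3$, and the partial derivatives of $\Psi_N$ generate $I_N$.
\end{lemma}

\begin{proof}
Drop the subscripts. Lift $\rho$ to a map of sets $\sigma\colon\pi_1N\to\GG(P)$. Write $\sigma(a)\sigma(b)=\kappa(a,b)\sigma(ab)$, and choose $w(a,b)\in I\otimes\fg$ with $\kappa\equiv1+w$ modulo $I^2$. Put $\varepsilon(a)=E(\sigma(a))\sigma(a)^{-1}\in\fm\otimes\fg$. Modulo $I^2$,
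\[
\Psi\equiv\sum\langle\varepsilon(a),\sigma(a)\cdot w(b,c)\rangle,
\]
summed with coefficients over a bar cycle representing the image of $[N]$. Thus $\Psi\in\fm I\subset\fm^3$.

Let $\partial$ be a partial derivative and put $\theta(a)=\partial(\sigma(a))\sigma(a)^{-1}\in P\otimes\fg$. For a $1$--cochain write $\delta\theta(a,b)=\theta(a)+\sigma(a)\cdot\theta(b)-\theta(ab)$. Since $I\subset\fm^2$, we have $\partial(I^2)\subset\fm I$. Differentiating the definitions gives
\[
\partial w\equiv\delta\theta\pmod I,\qquad
Ew\equiv\delta\varepsilon\pmod{\fm I},\qquad
\partial\varepsilon\equiv E\theta\pmod\fm.
\]
Modulo $\fm I$, the coboundary of the $2$--cochain $\langle\varepsilon(a),\sigma(a)\cdot\theta(b)\rangle$ is
\[
\langle\delta\varepsilon(a,b),\sigma(ab)\cdot\theta(c)\rangle-\langle\varepsilon(a),\sigma(a)\cdot\delta\theta(b,c)\rangle,
\]
and it sums to zero over the cycle. Therefore
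\[
\partial\Psi\equiv\sum\langle E\theta(a),w(b,c)\rangle+\sum\langle Ew(a,b),\theta(c)\rangle\pmod{\fm I}.
\]
The reduction $\bar\theta$ of $\theta$ modulo $\fm$ is an untwisted cocycle, and $w$ reduces to $\bar o$. By commutativity of the cup product and \eqref{weight}, the right side equals $4\langle\bar\theta\cup\bar o\rangle[N]$. As $\partial$ varies, $\bar\theta$ runs through a basis of $H^1(N;\fg)$. By Poincar\'e duality and \eqref{obs}, the partial derivatives span $I/\fm I$. Nakayama's lemma completes the proof.
\end{proof}

For a compact connected oriented $4$--manifold $U$, let $P_{\partial U}$ be the tensor product of the $P_N$ over its boundary components, and let $\Phi_U\in P_{\partial U}$ be the sum of their potentials. Join the base points by paths in $U$, so that representations can be restricted to the boundary. Let $\operatorname{rk}U$ be the rank of the intersection form of $U$ over $\ff$.

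\begin{lemma}\label{cob}
Restriction of representations lifts to a homomorphism $\phi\colon P_{\partial U}\to P_U$ such that $\phi(\Phi_U)$ is a sum of $23\operatorname{rk}U$ products $ff'$ with $f,f'\in\fm$. If $\operatorname{rk}U=0$, then $\phi(\Phi_U)=0$ and the images of the partial derivatives of $\Phi_U$ generate $I_U$.
\end{lemma}

\begin{proof}
Start with any lift $\phi$, and write $\Phi=\Phi_U$. By Lemma \ref{pot}, the ideal $J$ generated by the $\phi(\partial_i\Phi)$ is generated by the $\phi(I_N)$, so it lies in $I_U$. If a functional $l$ on $I_U/\fm I_U$ vanishes on $J$, then $l(\bar o)$ restricts to zero on $\partial U$. The kernel of $H^2(U;\fg)\to H^2(\partial U;\fg)$ has dimension $23\operatorname{rk}U$. So by \eqref{obs}, $I_U=J+J'$, where $J'$ is generated by $23\operatorname{rk}U$ elements.

The classes $\varepsilon$ and $o$ are natural, and $\partial U$ is null-homologous in $U$. Hence $\phi(\Phi)\in I_U^2\subset J^2+\fm J'$. Suppose that $\phi(\Phi)\in\fm^nJ^2+\fm J'$ for some $n\ge0$. Write
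\[
\phi(\Phi)\equiv\sum h_i\,\phi(\partial_i\Phi)\pmod{\fm J'},\qquad h_i\in\fm^nJ,
\]
and subtract $h_i$ from the image of the $i$th coordinate. This gives another lift. Since $\Phi\in\fm^3$, Taylor expansion shows that $J$ is unchanged and that the new image of $\Phi$ lies in $\fm^{n+1}J^2+\fm J'$. After finitely many steps it lies in $\fm J'$.
\end{proof}

\noindent\textbf{Edges and vertices.}\quad
Put $b=b_2(Z)$. The ranks of the intersection forms of the pieces add up to at most $b$. If an edge piece has nonzero form, merge it with one adjacent vertex piece, keep a collar of its other end as a product edge, and delete it from $\cale$. This removes at most $b$ edges from $\cale$; call the remaining set $\cale'$.

Index the hypersurfaces by $h$, orient them as boundaries of vertex pieces, and write $P_h$, $I_h$, $\Psi_h$ accordingly. If the end $h$ has a preferred circle, let $\fn_h\supset I_h$ be the ideal of $P_h$ that defines the representations killing this circle.

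Let $e$ be an edge with ends $h,h'$. If it has a $2$--handle, the vanishing of its form means that exactly one of its two preferred circles is nonzero in the first homology of its end. This follows by considering the kernel of $H_1$ of the boundary torus in the exterior of the attaching circle. Call that end $h$. In every case $H^1(C_e)$ restricts isomorphically to the end $h'$ and injectively to the end $h$. So the map $\phi$ of Lemma \ref{cob} is an isomorphism on $P_{h'}$ and onto on $P_h$. Choose coordinates $(x,y)$ on $P_h$ and $y'$ on $P_{h'}$ with $\phi(x)=0$ and $\phi(y)=\phi(y')$. There are $23$ coordinates $x$ if there is a $2$--handle, and none otherwise. Call the components of $x$ and $y-y'$ the \emph{equations} of $e$. We have
\[
\Psi_{h'}(y')=-\Psi_h(0,y').
\]
If there is a $2$--handle, then $\pi_1C_e$ is the quotient of the group of either end by its preferred circle. So $\fn_h$ and $\fn_{h'}$ are the preimages of $I_{C_e}$, and consequently
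\begin{equation}\label{pair}
x_1\in\fn_h,\qquad \nu:=\frac{\partial\Psi_h}{\partial x_1}(0,y')\in\fn_{h'}.
\end{equation}

Now apply Lemma \ref{cob} to the vertex pieces. For $v\in\calv$ the elements $m$ are independent in $H_1(U_v)$. We may therefore take $P_{U_v}$ to be a tensor product of a free algebra $P_v'$ with one copy of $u(\fg)^*$ for each $m$, where $\rho(m)$ is the tautological element of that copy. Setting every $\rho(m)=1$ gives a map $P_{\partial U_v}\to P_v'$. For $v\notin\calv$ put $P_v'=P_{U_v}$.

The equations of all the edges pull back to $\bigotimes P_v'$. Their linear parts define a map from the tangent space of this algebra to
\[
\bigoplus_eH^1(\partial C_e;\fg)/H^1(C_e;\fg).
\]
If we had not set $\rho(m)=1$, the Mayer--Vietoris sequence would embed the cokernel in $H^2(Z;\fg)$. Setting $\rho(m)=1$ does not change the image, because a class on $Z$ can take arbitrary values on the elements $m$. So the cokernel has dimension at most $23b$.

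The map would be onto if the coordinates of all the ends varied independently. We can thus make it onto by at most $23b$ steps of this kind: adjoin a new coordinate to some $P_v'$, and add it to the image of one coordinate of $P_{\partial U_v}$. Each step adds one product $ff'$, with $f,f'\in\fm$, to the image of $\Phi_{U_v}$. Then make the map bijective by setting some coordinates equal to zero.

We have constructed free algebras $B_v$ and maps $\psi_v\colon P_{\partial U_v}\to B_v$ such that the equations of all the edges pull back to a system of coordinates on $\bigotimes B_v$, and
\[
\psi_v(\Phi_{U_v})=\sum_{j=1}^{n_v}f_jf_j',\qquad f_j,f_j'\in\fm.
\]
Here $n_v$ is $23\operatorname{rk}U_v$ plus the number of coordinates adjoined at $v$. So
\[
n:=\sum_v n_v\le46b.
\]

\noindent\textbf{The power series.}\quad
For a free algebra $P$ let $\Omega(P)=P\otimes\Lambda(dy_1,dy_2,\dots)$ be its de Rham complex. Let $\int$ be the coefficient of $\prod y_i^4\,dy_i$; it vanishes on exact forms. Put $\Omega_h=\Omega(P_h)$, and give $\Omega_h[[\hbar]]$ the differential $\hbar d+d\Psi_h\wedge$.

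For an edge $e$ with ends $h,h'$, let
\[
\tau_e=\prod f^4\,df\in\Omega_h\otimes\Omega_{h'},
\]
the product running over the equations $f$ of $e$. This form is closed and is annihilated by each $f$ and each $df$. Since $\Psi_h+\Psi_{h'}$ lies in the ideal of the equations, $\tau_e$ is a cycle.

For a vertex $v$, define a functional on the tensor product of the complexes of its ends by
\[
Z_v(\omega)=\int\kappa_v\,\psi_v(\omega),\qquad
\kappa_v=\prod_{j=1}^{n_v}\ \sum_{i=0}^4\hbar^{4-i}\frac{(f_jf_j')^i}{i!}.
\]
Since $(ff')^4d(ff')=0$ for $f,f'\in\fm$, we have $\hbar\,d\kappa_v=\kappa_v\,d\psi_v(\Phi_{U_v})$. So the value of $Z_v$ on the boundary of $\omega$ is $\hbar\int d(\kappa_v\psi_v(\omega))=0$.

The form $\bigotimes\tau_e$ pulls back to the top monomial in a system of coordinates on $\bigotimes B_v$. Only the constant term of $\prod\kappa_v$ contributes to its integral, so
\begin{equation}\label{total}
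\Bigl(\bigotimes_vZ_v\Bigr)\Bigl(\bigotimes_e\tau_e\Bigr)=c\,\hbar^{4n},\qquad c\in\ff^\times.
\end{equation}

To bound the order from below, let $\KK_h$ be the homology of $(\Omega_h,d\Psi_h\wedge)$. It is a $P_h$--module on which $d$ induces a differential. Let $\LL_h$ be the homology of $(\KK_h,d)$. For an end of an edge of $\cale'$, let $\LL_h^+\subset\LL_h$ consist of the classes represented by $d$--cycles in $\fn_h\KK_h$. Each $\tau_e$ defines a class $[\tau_e]\in\LL_h\otimes\LL_{h'}$. If $n_v=0$, then $Z_v$ vanishes on the images of both $d$ and $d\Phi_{U_v}\wedge$, and so defines a functional on the tensor product of the $\LL_h$ over the ends in $U_v$.

\begin{lemma}\label{edge}
For $e\in\cale'$ we have $[\tau_e]\in\LL_h^+\otimes\LL_{h'}+\LL_h\otimes\LL_{h'}^+$.
\end{lemma}

\begin{proof}
Take a homogeneous functional on $\LL_{h'}$ that vanishes on $\LL_{h'}^+$. It is induced by a functional on $\KK_{h'}$ vanishing on $d\KK_{h'}+\fn_{h'}\KK_{h'}$, and this in turn by a homogeneous functional $\zeta$ on $\Omega_{h'}$ vanishing on $d\Psi_{h'}\wedge\Omega_{h'}$. By \eqref{pair}, it suffices to show that $(1\otimes\zeta)\tau_e=x_1\beta$ for some form $\beta$ with $d\Psi_h\wedge\beta=0$.

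We have $d\nu\wedge\omega=d(\nu\omega)-\nu\,d\omega$ and $\nu\in\fn_{h'}$. So $\zeta(d\nu\wedge\omega)=0$ whenever $d\Psi_{h'}\wedge\omega=0$. Hence there is a homogeneous functional $\eta$ with
\[
\zeta(d\nu\wedge\omega)=\eta(d\Psi_{h'}\wedge\omega)\quad\text{for all }\omega\in\Omega_{h'}.
\]
Let $\tau'$ be obtained from $\tau_e$ by replacing the factor $x_1^4\,dx_1$ with $x_1^3\,dx_1$. Modulo $x_1^2$ and the other equations, $\Psi_h+\Psi_{h'}$ equals $x_1\nu$. Therefore $(d\Psi_h+d\Psi_{h'})\wedge\tau'=d\nu\wedge\tau_e$. Applying $1\otimes\zeta$ gives
\[
d\Psi_h\wedge(1\otimes\zeta)\tau'=\pm(1\otimes\eta)(d\Psi_{h'}\wedge\tau_e)=\mp\,d\Psi_h\wedge(1\otimes\eta)\tau_e.
\]
Take $\beta=(1\otimes\zeta)\tau'\pm(1\otimes\eta)\tau_e$. Since $x_1\tau'=\tau_e$ and $x_1\tau_e=0$, it has both required properties.
\end{proof}

\begin{lemma}\label{vertex}
Let $v\in\calv$ and $n_v=0$. Then $Z_v$ vanishes on any tensor product of classes in the $\LL_h$ of which three lie in the subspaces $\LL_h^+$.
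\end{lemma}

\begin{proof}
Let $h_1,h_2,h_3$ be the three ends, in increasing order of their indices, and let $\ell$ be the triple of these indices. Write $\Phi=\Phi_{U_v}$. Let $\omega\in\Omega(P_{\partial U_v})$ satisfy $d\Phi\wedge\omega=0$. We show that $\psi_v(\omega)$ is annihilated by $\psi_v(\fn_{h_1}\fn_{h_2}\fn_{h_3})$, which proves the lemma.

Let $S$ be the algebra generated by elements $\epsilon_{ij}$ of square zero, for $1\le i\le3$ and $1\le j\le r$, and let $\epsilon$ be their product. Choose any $\xi_{ij}\in\fg$. Deform the quotient map $P_{U_v}\to B_v$ to a map $P_{U_v}\to S\otimes B_v$ as follows. Send the $j$th letter $m$ in the commutator belonging to $\ell$ and $h_i$ to $1+\epsilon_{ij}\xi_{ij}$, and send the other letters $m$ to $1$. Let $\omega'\in S\otimes\Omega(B_v)$ be the resulting image of $\omega$.

Contracting $d\Phi\wedge\omega=0$ with a coordinate vector field shows that each $(\partial_i\Phi)\omega$ is a multiple of $d\Phi$. By Lemma \ref{cob}, the image of $\Phi$ is zero and the $\partial_i\Phi$ generate $I_{U_v}$. So $I_{U_v}$ annihilates $\omega'$, and in particular it annihilates $\psi_v(\omega)$.

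Lift the value of $\rho$ on the letter $\alpha$ of $h_i$ to $\GG(P_{U_v})$, and let $a_i\in\GG(B_v)$ be its image. Put
\[
u_i=\ad\xi_{ir}\cdots\ad\xi_{i2}\,(\xi_{i1}-a_i\cdot\xi_{i1})\in B_v\otimes\fg.
\]
In $\GG(S\otimes B_v)$ the commutators of the other triples are trivial. The three commutators of $\ell$ are congruent to $1$ modulo the respective products $\prod_j\epsilon_{ij}$, so their commutators of weight four are trivial too. The test word therefore takes the value $1\pm\epsilon[[u_1,u_2],u_3]$. This value is $1$ modulo $I_{U_v}$. Since $\epsilon\omega'=\epsilon\psi_v(\omega)$, every coordinate of $[[u_1,u_2],u_3]$ annihilates $\psi_v(\omega)$.

Since $\fg$ is perfect, the span of the products of exactly $j$ operators $\ad\xi$ increases with $j$, and it does so strictly until it stabilizes. By Burnside's theorem it is all of $\operatorname{End}\fg$ for $j=23^2=r-1$. By multilinearity we may therefore replace each product $\ad\xi_{ir}\cdots\ad\xi_{i2}$ by any endomorphism. Take endomorphisms of rank one, with images spanned by $\eta_1,\eta_2,\eta_3$ such that $[[\eta_1,\eta_2],\eta_3]\ne0$. It follows that $\mathfrak a_1\mathfrak a_2\mathfrak a_3$ annihilates $\psi_v(\omega)$, where $\mathfrak a_i\subset B_v$ is generated by the matrix entries of the operator $1-a_i$ on $B_v\otimes\fg$.

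Because $\fg$ has no center, the corresponding entries for the tautological element generate the maximal ideal of $u(\fg)^*$. So $a_i\equiv1$ modulo $\mathfrak a_i$. The preferred circle of $h_i$ is conjugate to its letter $\alpha$, and hence $\psi_v(\fn_{h_i})\subset\mathfrak a_i+I_{U_v}B_v$. This proves the assertion.
\end{proof}

\noindent\textbf{The count.}\quad
Each complex $\Omega_h[[\hbar]]$ is a direct sum of copies of $\ff[[\hbar]]$ and of two-term complexes with differential $\hbar^j$, $j\ge0$. Let $\Omega_h'$ be the sum of all the summands except those with $j=0$ or $1$. Then $\Omega_h'/\hbar=\LL_h$. The projection onto $\Omega_h'$ induces the identity on $\LL_h$, and also on homology after $\hbar$ is inverted. So \eqref{total} is unchanged if each $\tau_e$ is replaced by its projection, which reduces modulo $\hbar$ to $[\tau_e]$.

Choose a homogeneous basis of each $\Omega_h'$. For the ends of edges of $\cale'$, choose it so that a subset, the \emph{active} elements, reduces to a basis of $\LL_h^+$. Expand \eqref{total} in these bases. A term assigns a basis element to each end, and up to sign it is a product of one coefficient for each edge and one for each vertex. Some term has order at most $4n$ in $\hbar$.

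For that term, let $\lambda$ be the number of edges of $\cale'$ with neither end active, and let $\mu$ be the number of vertices of $\calv$ with at least three active ends. By Lemma \ref{edge}, each of these $\lambda$ edges contributes a factor of $\hbar$. By Lemma \ref{vertex}, so does each of these $\mu$ vertices, except for at most $n$ with $n_v>0$. Hence $\lambda+\mu\le5n$.

Every other edge of $\cale'$ has an active end. A vertex has at most six active ends, and all but $\mu$ of the vertices have at most two. So $|\cale'|-\lambda\le2|\calv|+4\mu$, and
\[
|\cale|-2|\calv|\le b+4(\lambda+\mu)\le b+20n\le921\,b.
\]
This proves Proposition \ref{ineq}, and with it Theorems \ref{config} and \ref{main}. \qed

\end{document}
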